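\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\free}{\mathrm{free}}
\newcommand{\lay}{\mathrm{lay}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Saturation and explosive growth\\ for kinetic instabilities near threshold}
\author{Claude}
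\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study electrostatic waves in a weakly collisional plasma whose equilibrium lies at distance $\eps$ from a simple instability threshold. Berk, Breizman and Pekker predicted in 1996 that the wave amplitude obeys a cubic equation with memory, leading either to saturation or to explosive growth. We derive this equation from the multi-species Vlasov--Poisson--Fokker--Planck system, with an error bound, for unprepared analytic data of size $\eps^{5/2}$. The collisionless case is included. When the cubic term is stabilising and velocity diffusion dominates the growth rate, we prove that the approximation holds for all time, up to a phase, and obtain the predicted saturation level with its exact constant. Without collisions, we construct explosive solutions of the kinetic system itself whenever the cubic coefficient is nonzero. The equilibrium at threshold is then nonlinearly unstable, although it has no growing mode.
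\end{abstract}

\section{The model and main results}

A wave in a plasma exchanges energy with the particles moving at its phase velocity. If one population feeds the wave slightly faster than the rest of the medium absorbs it, the wave is weakly unstable, and nonlinear effects decide its fate. Alfv\'en waves driven by fast ions in a tokamak are the standard example: they may settle at a small steady amplitude, pulsate, or burst \cite{Br97,Fa98}.

The basic model is one-dimensional and electrostatic. Consider finitely many species $j$, with charges $q_j$ and charge-to-mass ratios $\alpha_j$, in a neutralising background. Their distributions are $\mu_j^\eps(v)+f_j(t,x,v)$, where $x\in\T=\R/2\pi\mathbb Z$ and $v\in\R$, and
\begin{equation}\label{VP}
\begin{aligned}
&\pa_tf_j+v\pa_xf_j+\alpha_jE\,\pa_v(\mu_j^\eps+f_j)=\nu\eps^3\pa_v^2f_j-\kappa\eps f_j,\\
&\pa_xE=\rho+\rho_b,\qquad \pa_t\rho_b+\sigma\pa_xE=0,\qquad \rho=\sum_jq_j\int_\R f_j\dd v .
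\end{aligned}
\end{equation}
The field $E$ has zero mean. The parameters describe three mechanisms.
\begin{itemize}
\item The profiles $\mu_j^\eps=\mu_j+\eps m_j$ drive or damp the wave. The $\mu_j$ will be exactly at threshold, and $0<\eps\ll1$.
\item Velocity diffusion and Krook relaxation, with fixed $\nu,\kappa\ge0$, restore these profiles. The powers of $\eps$ make both act on resonant particles over times of order $1/\eps$.
\item A background of conductivity $\sigma\ge0$, carrying the charge $\rho_b$, absorbs the wave.
\end{itemize}
One species with $\sigma>0$ gives a fully self-consistent Berk--Breizman model. For $\sigma=\nu=\kappa=0$, \eqref{VP} is the multi-species Vlasov--Poisson system.

Fix $\theta>0$. We call a real function of $v$, or of $(x,v)$, \emph{analytic} if it extends holomorphically to $|\Im x|,|\Im v|\le\theta$ and its translates in this strip are bounded in $L^1$. We take $\mu_j,m_j$ analytic, and the initial data
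\begin{equation}\label{data}
f_j(0)=\eps^{5/2}g_j,\qquad \rho_b(0)=0,
\end{equation}
where the $g_j$ are analytic and have zero integral. Linear stability is read from the dielectric function
\[
D_k(z)=1+\frac\sigma z+\int_0^\infty t\,\e^{-zt}\hat M_1(kt)\dd t,\qquad M_n=\sum_jq_j\alpha_j^n\mu_j .
\]
Being at a simple threshold means that, for some $\omega\in\R$,
\begin{equation}\label{H}\tag{H}
\text{the only zero of the $D_k$, $k\ge1$, in $\Re z\ge0$ is a simple zero of $D_1$ at $-\ii\omega$.}
\end{equation}

Berk, Breizman and Pekker \cite{BBP96} argued that the slow amplitude $A(T)$, $T=\eps t$, of the critical wave solves
\begin{equation}\label{BB}
\begin{gathered}
A'=\lambda A-\beta N(A),\\
N(A)(T)=\int_0^\infty\!\!\int_0^\infty Q(\tau,s)\,A(T-\tau)A(T-\tau-s)\bar A(T-2\tau-s)\dd s\dd\tau ,\\
Q(\tau,s)=\tau^2\exp\big(-\nu\tau^2(\tfrac23\tau+s)-\kappa(2\tau+s)\big).
\end{gathered}
\end{equation}
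The diffusive kernel is from \cite{Br97,BBP97}. In the Cauchy problem one sets $A=0$ for $T<0$. These works predict steady saturation for strong collisions and self-similar explosion for weak ones. An equation of the same form had been found by Hickernell \cite{Hi84} for critical layers in shear flows. For collisionless plasmas with mobile ions, Crawford and Jayaraman \cite{CJ96} obtained the scale $\eps^{5/2}$ from an unstable manifold expansion. Balmforth and Kerswell \cite{BK02} studied that problem by matched asymptotics and numerics, and found that growth continues past this scale. See \cite{BMT13} for a review, \cite{DG19} for the strongly diffusive limit of \eqref{BB}, and \cite{BM18} for a related Vlasov--Fokker--Planck bifurcation.

To our knowledge, all these nonlinear analyses are formal or numerical. The rigorous theory of Landau damping, without collisions \cite{MV11} or with weak ones \cite{Be17,CLN23}, needs a stability margin, which is absent here. Nonlinear instability theorems such as \cite{GS95} show that solutions leave a neighbourhood of a fixed unstable equilibrium, but do not describe what follows. Our aim is to justify \eqref{BB} and to establish both saturation and explosion for \eqref{VP}.

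\subsection{Statements and outline of the proof}

The coefficients and the initial value for \eqref{BB} are
\begin{equation}\label{coef}
\begin{gathered}
\beta=\frac{2\pi\ii\,M_3'(\omega)}{D_1'(-\ii\omega)},\qquad
A_0=\frac1{\ii D_1'(-\ii\omega)}\sum_jq_j\int_0^\infty\e^{\ii\omega t}\hat g_{j,1}(t)\dd t,\\
\lambda=-\frac1{D_1'(-\ii\omega)}\sum_jq_j\alpha_j\int_0^\infty t\,\e^{\ii\omega t}\big(\hat m_j(t)-\kappa t\hat\mu_j(t)\big)\dd t .
\end{gathered}
\end{equation}
Picard iteration gives a unique maximal solution $A$ on an interval $[0,T_*)$ with $A(0)=A_0$.

\begin{theorem}[Validity of the cubic equation]\label{thm1}
Assume \eqref{H}, let $\nu,\kappa\ge0$, and let $T_0<T_*$. There are $C,b,\eps_0>0$ such that, for $\eps\le\eps_0$, problem \eqref{VP}--\eqref{data} has a unique solution $f_j\in C([0,T_0/\eps];W^{1,1})$, and on this interval
\[
\big\|E(t)-2\eps^{5/2}\Re\big(A(\eps t)\e^{\ii(x-\omega t)}\big)\big\|_{L^\infty}\le C\eps^{5/2}\big(\eps^{1/2}+\e^{-bt}\big).
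\]
\end{theorem}

The term $\e^{-bt}$ is the Landau damping of the noncritical part of the data. For $\nu>0$ the kernel $Q$ has finite mass $Q_0$, and we can reach infinite times.

\begin{theorem}[Saturation]\label{thm2}
Assume \eqref{H}, $\nu>0$ and $\Re\beta>0$. There is $\gamma_0>0$, depending only on $\beta,\nu,\kappa$, with the following property. Suppose that
\[
0<\gamma:=\Re\lambda\le\gamma_0,\qquad 0<|A_0|\le A_\infty:=\Big(\frac{\gamma}{Q_0\Re\beta}\Big)^{1/2}.
\]
Then $T_*=\infty$ and $|A(T)|\to A_\infty$. Moreover, there are $C,b,\eps_0>0$ such that, for $\eps\le\eps_0$, the solution of \eqref{VP}--\eqref{data} is global and, for some real phase $\vartheta_\eps(t)$,
\[
\big\|E(t)-2\eps^{5/2}|A(\eps t)|\cos(x+\vartheta_\eps(t))\big\|_{L^\infty}\le C\eps^{5/2}\big(\eps^{1/2}+\e^{-bt}\big)\qquad\text{for all }t\ge0 .
\]
\end{theorem}

For $\kappa=0$ one has $Q_0=(3/2)^{1/3}\Gamma(4/3)\nu^{-4/3}$. Take one species with $\alpha_1=1$, and use the customary notation $\nu_{\rm eff}=\eps\nu^{1/3}$, $\gamma_L=\frac12\Re\beta$ and $\omega_B^2=2\eps^{5/2}A_\infty$. The saturated bounce frequency is then
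\[
\omega_B=1.18\ldots\times\nu_{\rm eff}\,(\eps\gamma/\gamma_L)^{1/4},
\]
which is the law of \cite{BBP97,DG19}.

\begin{theorem}[Explosive instability]\label{thm3}
Assume \eqref{H} and $\beta\ne0$, and let $\nu=\kappa=0$, $m_j=0$. There are $c>0$, $\varsigma\in\R$, $t_*<0$ and a classical solution of \eqref{VP} on $(-\infty,t_*]$ such that, as $t\to-\infty$,
\begin{gather*}
E(t,x)=2c|t|^{-5/2}\cos\big(x-\omega t-\varsigma\log|t|\big)+O(|t|^{-13/5}),\\
\|f_j(t)\|_{W^{1,1}\cap W^{1,\infty}}=O(|t|^{-1/2}),\qquad \|\rho_b(t)\|_{L^\infty}=O(|t|^{-3/2}).
\end{gather*}
\end{theorem}

Starting this solution at a very negative time, we get arbitrarily small perturbations in $W^{1,1}\cap W^{1,\infty}$ whose field reaches a fixed size. The same distributions are also small perturbations of every nearby equilibrium, on either side of the threshold. In this topology, therefore, no bound on the collisionless field can tend to zero with the growth rate and the size of the data. By comparison, the undamped waves of Lin and Zeng \cite{LZ11} have fields that remain small.

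\begin{remark}
The equation $\Im D_1(-\ii\omega)=0$ reads $\pi M_1'(\omega)=\sigma/\omega$, the right-hand side being zero if $\sigma=0$. For one species, $\beta\neq0$ exactly when $\sigma>0$. For the two-species Vlasov--Poisson system,
\[
M_3'(\omega)=(\alpha_1^2-\alpha_2^2)q_1\alpha_1\mu_1'(\omega),
\]
so $\beta\ne0$ unless $|\alpha_1|=|\alpha_2|$ or both profiles have zero slope at $\omega$. Appendix \ref{app} gives explicit examples.
\end{remark}

\begin{remark}
We do not treat the pulsating regimes observed at intermediate collision rates. Nor do we prove that the explosive solution is stable, or that collisionless solutions with data \eqref{data} approach it.
\end{remark}

We keep the field inside the advection--diffusion propagator, and impose self-consistency afterwards through a Volterra equation. This scheme is used by Coti Zelati, Dietert and G\'erard-Varet \cite{CDG24} for active suspensions, where the resolvent is integrable. Here the resolvent has a pole within $O(\eps)$ of the imaginary axis. The proof has four steps.
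\begin{itemize}
\item The charge produced by a prescribed field of size $\eps^{5/2}$ is a convergent series, in which each further factor of the field gains $\eps^{1/2}$ (Section \ref{sec2}). On finite and ancient time intervals we use weights of Cauchy--Kovalevskaya type. On $[0,\infty)$ we use enhanced dissipation.
\item The pole costs a factor $\eps^{-1}$, so the quadratic and cubic terms need a finer analysis (Section \ref{sec3}). Only one of them matters: the third-order echo retained in the formal derivations.
\item We solve for the damped part of the field, and obtain an exact scalar equation close to \eqref{BB} (Section \ref{sec4}).
\item We show that the saturating and the self-similar solutions of \eqref{BB} persist for this equation (Section \ref{sec5}).
\end{itemize}

\subsection{Notation}

The Fourier transform is $\hat f_k(\eta)=\frac1{2\pi}\iint f\e^{-\ii kx-\ii\eta v}\dd x\dd v$. A function of $v$ alone has only the mode $k=0$, and we then omit the index. Analytic functions have all their derivatives in $L^1$ and satisfy $|\hat g_k(\eta)|\lesssim\e^{-\theta(|k|+|\eta|)}$. A \emph{field} is a real function $E=\sum_{k\ne0}E_k(t)\e^{\ii kx}$. The Laplace transform is denoted by $\cL$, and $*$ is convolution over the past. A map is \emph{causal} if its output up to any time depends only on its input up to that time.

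Constants in $\lesssim$, $O(\cdot)$ and Lipschitz bounds are independent of $\eps,t,k,\eta$. They may depend on the fixed data, on $T_0$, and on the radius of the ball under consideration. We always take $\eps$ small in terms of these quantities.

\section{Prescribed fields: bilinear estimates}\label{sec2}

We work in three settings at once, one for each theorem. Each consists of a time interval $I$, a scale $h(t)$ and an exponent $\delta$.
\begin{itemize}
\item[(F)] $I=[0,T_0/\eps]$, $h=\eps$, $\delta=\frac12$.
\item[(G)] $I=[0,\infty)$, $h=\eps$, $\delta=\frac12$, and $\nu>0$.
\item[(A)] $I=(-\infty,-1/\eps]$, $h=1/|t|$, $\delta=\frac25$, and $\nu=\kappa=0$, $m_j=g_j=0$.
\end{itemize}
In (A), $\eps$ only fixes the end of the interval. In all cases $h$ is nondecreasing and $h\le\eps$. Put $d=\frac52-\delta$.

\subsection{Function spaces and the Duhamel operator}

The collisional damping along a free characteristic is
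\[
S_k(u,\eta)=\exp\Big(-\kappa\eps u-\nu\eps^3\int_0^u(\eta+ku')^2\dd u'\Big).
\]
The integral is at least $\max(u\eta^2/4,\,k^2u^3/12)$. Since $\eps u\le T_0$ in (F), we have in both (F) and (G)
\begin{equation}\label{S}
S_k(u,\eta)\lesssim\e^{-2\eps u}\qquad(k\neq0,\ u\in I).
\end{equation}
With $\eta_s=\eta+k(t-s)$, define
\[
(\cB_E\varphi)_k(t,\eta)=-\ii\sum_{l\ne0}\int_{\inf I}^tS_k(t-s,\eta)\,\eta_s\,E_l(s)\,\varphi_{k-l}(s,\eta_s)\dd s .
\]
Duhamel's formula for the first equation of \eqref{VP} is
\begin{equation}\label{duh}
\hat f_j=\varphi_j^\free+\alpha_j\cB_E\hat\mu_j^\eps+\alpha_j\cB_E\hat f_j,\qquad
\varphi^\free_{j,k}=\eps^{5/2}S_k(t,\eta)\hat g_{j,k}(\eta+kt).
\end{equation}

In (F) and (A) we use the weights
\[
p(t)=c_1\int_{\inf I}^th^d,\qquad r(t)=\frac\theta2-\int_{\inf I}^tp,\qquad \mathsf w_k=\e^{-p(t)|\eta|},
\]
where $c_1>0$ is independent of $\eps$ and so small that $r\ge3\theta/8$. This is possible in (A) because $d>2$ there. In (G) we take $r=\theta/2$ and $\mathsf w_k=\mathbf 1_{k\ne0}+\eps|\eta|$. For $n\ge0$, set
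\[
\|E\|_{Y^n}=\sum_{k\ne0}\sup_{t\in I}\frac{\e^{r|k|}|E_k|}{h^n},\qquad
\|\varphi\|_{X^n}=\sum_k\sup_{t\in I,\,\eta}\frac{\e^{r|k|}\mathsf w_k|\varphi_k|}{h^n}.
\]
The elements of these spaces are continuous, except possibly at $(k,\eta)=(0,0)$. We use three elementary facts. For $n\le n'$, the embeddings $X^{n'}\subset X^n$ and $Y^{n'}\subset Y^n$ have norm at most $\eps^{n'-n}$. The trace on $\{\eta=0,\ k\ne0\}$ is bounded from $X^n$ to $Y^n$. Finally, since $\e^{r|k|}h^{-n}$ is nonincreasing in time, modewise convolution with measures on $[0,\infty)$ of uniformly bounded mass is bounded on $Y^n$.

\begin{lemma}\label{lem:bil}
For $n\ge\frac52$ and $n'\ge0$, with constants independent of $n,n'$,
\begin{gather}
\|\cB_E\varphi\|_{X^{n+n'-d}}\lesssim\|E\|_{Y^n}\|\varphi\|_{X^{n'}},\label{bil}\\
\|\cB_E\hat\mu_j^\eps\|_{X^n}\lesssim\|E\|_{Y^n},\qquad\|\varphi_j^\free\|_{X^{5/2}}\lesssim1 .\label{src}
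\end{gather}
Estimate \eqref{bil} also holds if $r$ is replaced by $r-5\theta/8$ in the two $X$ norms.
\end{lemma}

\begin{proof}
Let $\mathsf E_l$ and $\mathsf P_k$ be the terms of the sums defining $\|E\|_{Y^n}$ and $\|\varphi\|_{X^{n'}}$.

In (F) and (A), the function $\phi(s)=r(s)|k|-p(s)|\eta_s|$ satisfies $\phi'\le-c_1h^d|\eta_s|$, because $r'=-p$. Using $|k|\le|l|+|k-l|$ and the monotonicity of $h$, we get
\[
\frac{\e^{\phi(t)}|(\cB_E\varphi)_k(t,\eta)|}{h(t)^{n+n'-d}}
\le\sum_l\mathsf E_l\mathsf P_{k-l}\int_{\inf I}^th^d|\eta_s|\e^{\phi(t)-\phi(s)}\dd s
\le\frac1{c_1}\sum_l\mathsf E_l\mathsf P_{k-l}.
\]
Summation over $k$ gives \eqref{bil}.

In (G) we have $d=2$. For $k\ne0$, use $|\eta_s|\le\eps^{-1}\mathsf w_{k-l}(\eta_s)$ and
\[
(1+\eps|\eta|)\int_0^\infty S_k(u,\eta)\dd u\lesssim(1+\eps|\eta|)\min(\eps^{-1},\eps^{-3}\eta^{-2})\lesssim\eps^{-1}.
\]
For $k=0$ we have $\eta_s=\eta$ and $\mathsf w_{-l}\ge1$, while $\eps\eta^2\int_0^\infty S_0(u,\eta)\dd u\le\nu^{-1}\eps^{-2}$. In both cases the loss is $\eps^{-2}$, which proves \eqref{bil}.

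The shifted radius lies in $[-\theta/4,-\theta/8]$. It has the same derivative as $r$ and smaller modulus, so the same proof applies with $|k-l|\le|k|+|l|$.

For \eqref{src}, note that $\mathsf w_k(\eta)S_k(t-s,\eta)\lesssim(1+|k|)(1+|\eta_s|)$ in every setting, by \eqref{S} in case (G). Taking $s=0$ bounds $\varphi_j^\free$. The other estimate follows from $\int(1+|\eta_s|)|\eta_s\hat\mu_j^\eps(\eta_s)|\dd s\lesssim|k|^{-1}$ for $k\ne0$.
\end{proof}

\subsection{Expansion of the charge density}

Let $M_n^\eps=\sum_jq_j\alpha_j^n\mu_j^\eps$. For $k\ne0$ and $n\ge2$, set
\begin{gather*}
\rho_k^\free(t)=\sum_jq_j\varphi^\free_{j,k}(t,0),\qquad K_k(u)=uS_k(u,0)\hat M_1^\eps(ku),\\
\cR_n(E)_k(t)=\Big(\cB_E^n\hat M_n^\eps+\sum_jq_j\alpha_j^{n-1}\cB_E^{n-1}\varphi_j^\free\Big)_k(t,0),\qquad \cR=\sum_{n\ge2}\cR_n .
\end{gather*}
By Lemma \ref{lem:bil}, on any ball of $Y^{5/2}$,
\begin{equation}\label{Rn}
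\cR_n:Y^{5/2}\to Y^{5/2+(n-1)\delta}\quad\text{is bounded and Lipschitz, with constants $C^n$.}
\end{equation}
If one of the fields in the multilinear expression belongs to $Y^{5/2+2\delta}$, the exponent improves by $2\delta$.

\begin{lemma}\label{lem:rho}
Let $E$ belong to a fixed ball of $Y^{5/2}$. The first equation of \eqref{VP} has a classical solution $f_j\in C(I;W^{1,1})$, with data \eqref{data} in (F) and (G), and with $\|f_j(t)\|_{W^{1,1}\cap W^{1,\infty}}\lesssim|t|^{-1/2}$ in (A). Its charge has zero mean and satisfies
\begin{equation}\label{rho}
\rho_k=\rho_k^\free-\ii k\,K_k*E_k+\cR(E)_k\qquad(k\ne0).
\end{equation}
\end{lemma}

\begin{proof}
In (F) and (G) the equation is linear, and all $x$-derivatives of $E$ are bounded, so existence is standard.

In (A), let $(x(s),v(s))$ be the characteristic ending at $(x,v)$ at time $t$. We have $|E|+|\pa_xE|\lesssim|s|^{-5/2}$ and
\[
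\int_{-\infty}^t(1+t-s)|s|^{-5/2}\dd s\lesssim|t|^{-1/2}\ll1 .
\]
The variational equation therefore gives $|\nabla_{x,v}x(s)|\lesssim1+t-s$. Hence $V=v(-\infty)$ exists, with $|V-v|\lesssim|t|^{-3/2}$ and $|\nabla_{x,v}(V-v)|\lesssim|t|^{-1/2}$. Then $f_j=\mu_j(V)-\mu_j(v)$ is a solution with the stated bound. Letting the initial time tend to $-\infty$ shows that it satisfies \eqref{duh}.

In all settings $\iint f_j=0$, and $(1+|\eta|)\hat f_j$ is bounded on $I\cap(-\infty,t_1]$ for every $t_1$. On that interval, $\hat f_j$ thus belongs to the space $X^0$ with the negative radius $r-5\theta/8$. The operator $\cB_E$ has norm $O(\eps^\delta)$ on this space. So $\hat f_j$ is the sum of the Neumann series of \eqref{duh}, and its trace at $\eta=0$ gives \eqref{rho}.
\end{proof}

\section{Prescribed fields: the cubic echo}\label{sec3}

For a continuous amplitude $a:I\to\mathbb C$, set $|a|_n=\sup_Ih^{-n}|a|$. If $a$ is locally Lipschitz, set $\tn a=|a|_{5/2}+|a'|_{7/2}$. In (F) and (G) we extend $a$ by zero to $t<0$. We consider fields
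\begin{equation}\label{Ea}
E^a=2\Re\big(a(t)\e^{\ii(x-\omega t)}\big)+E^\lay,\qquad |E_k^\lay(t)|\lesssim\eps^{5/2}\e^{-\theta|k|-bt},
\end{equation}
where $b>0$ and the initial layer $E^\lay$ are fixed, and $E^\lay=0$ in (A). Let $N_\eps$ be the operator $N$ with kernel $\eps^{-2}Q(\eps\tau,\eps s)$. In (A) this kernel is $\tau^2$.

\begin{proposition}\label{prop:echo}
On bounded sets, the following maps are bounded and Lipschitz:
\begin{itemize}
\item[(i)] $a\mapsto\cR_2(E^a)$, from $|\cdot|_{5/2}$ to $Y^4$;
\item[(ii)] $a\mapsto\e^{\ii\omega t}\cR_3(E^a)_1-2\pi M_3'(\omega)N_\eps(a)$, from $\tn\cdot$ to $|\cdot|_{9/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Both maps are real polynomials in $a$ of degree at most three. By polarisation, it suffices to prove boundedness.

For nonzero integers $l_1,\dots,l_n$ and times $t=t_0>t_1>\dots>t_n$ in $I$, put
\[
k_0=k,\quad k_i=k_{i-1}-l_i,\quad u_i=t_{i-1}-t_i,\quad\eta_0=0,\quad\eta_i=\eta_{i-1}+k_{i-1}u_i .
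\]
Iterating the definition of $\cB_E$ gives
\begin{equation}\label{path}
(\cB_E^n\varphi)_k(t,0)=(-\ii)^n\sum_{l_1,\dots,l_n}\int\varphi_{k_n}(t_n,\eta_n)\prod_{i=1}^nS_{k_{i-1}}(u_i,\eta_{i-1})\,\eta_i\,E_{l_i}(t_i)\dd t_i .
\end{equation}

\emph{Step 1: terms containing $\varphi_j^\free$ or $E^\lay$.} These occur only in (F) and (G). Let $\mathsf k=\max|k_i|$. We have $k_0\neq0$, and a segment with $k_{i-1}=0$ leaves $\eta$ unchanged. So \eqref{S} gives
\begin{equation}\label{etas}
S_{k_0}|\eta_1|\lesssim\mathsf k\,\eps^{-1},\qquad S_{k_0}S_{k_1}|\eta_1\eta_2|\lesssim\mathsf k^2\eps^{-2}\e^{-\eps u_1}.
\end{equation}
Consider a term of $\cR_n$, with $n=2$ or $3$.

If it contains $\varphi_j^\free$, it has $n-1$ time integrals and a factor $\e^{-\theta|\eta_{n-1}+k_{n-1}t_{n-1}|}$. The quantity in the modulus is affine in $t_{n-1}$, with slope $-l_{n-1}\ne0$. The integral in $t_{n-1}$ is therefore $O(1)$.

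Otherwise it has $n$ time integrals, a factor $\eta_n\hat M_n^\eps(\eta_n)$, and a factor $\e^{-bt_i}\le\e^{-bt_n}$ from the layer. Now $\eta_n$ is affine in $t_{n-1}$ with slope $-l_{n-1}$. Integrating first in $t_{n-1}$ and then in $t_n$ again gives $O(1)$.

For $n=2$ no integral remains, and we obtain $\eps^5\eps^{-1}=\eps^4$. For $n=3$ the integral in $t_1$ remains, and we obtain $\eps^{15/2}\eps^{-3}=\eps^{9/2}$. Each field and each datum decays at rate $\theta$ in its wave number, and these wave numbers add up to $k$. The sums thus converge even with the weight $\mathsf k^2\e^{\theta|k|/2}$.

\emph{Step 2: waves without echo.} In the remaining terms $l_i=\pm1$ and $k_n=0$. For $n=2$ this forces $k=\pm2$ and $|\eta_2|=2u_1+u_2$. The decay of $\hat M_2^\eps(\eta_2)$ gives the bound $h^5$, which completes (i).

For $n=3$ and $k=1$, the pair $(k_1,k_2)$ is $(2,1)$, $(0,1)$ or $(0,-1)$. In the first case $\eta_3=u_1+2u_2+u_3$, and the term is $O(h^{15/2})$.

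In the other two cases write $\tau=u_1$ and $s=u_2$, so that $\eta_1=\eta_2=\tau$. On $\{t_2\in I\}$ introduce the measure
\[
\mathrm d\mathsf p=\tau^2S_1(\tau,0)S_0(s,\tau)\,h(t_1)^{5/2}h(t_2)^5\dd s\dd\tau .
\]
It satisfies
\begin{equation}\label{mass}
\int\mathrm d\mathsf p\lesssim h(t)^{7/2},\qquad\int\e^{-\theta\tau/2}\dd\mathsf p\lesssim h(t)^{9/2}.
\end{equation}
In (F) and (G) this follows from \eqref{S} and $\tau^2\int_0^{t_1} S_0(s,\tau)\dd s\lesssim\eps^{-3}$. In (A) it follows from $\int h(t_2)^5\dd s\lesssim(|t|+\tau)^{-4}$. For the pair $(0,1)$ we have $\eta_3=\tau+u_3$, so the second bound in \eqref{mass} controls this term.

\emph{Step 3: the echo.} For the pair $(0,-1)$ we have $(l_1,l_2,l_3)=(1,1,-1)$. Use $\zeta=\eta_3=\tau-u_3$ as a variable. Then $t_1+t_2-t_3=t-\zeta$, and the term, multiplied by $\e^{\ii\omega t}$, equals
\[
\iint\tau^2S_1(\tau,0)S_0(s,\tau)\,a(t_1)a(t_2)\int_{-\infty}^\tau\ii\zeta\hat M_3^\eps(\zeta)\e^{\ii\omega\zeta}\,\Psi(\tau-\zeta)\dd\zeta\dd s\dd\tau ,
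\]
where $\Psi(u)=S_{-1}(u,\tau)\bar a(t_2-u)$.

We replace $\Psi(\tau-\zeta)$ by $\Psi(\tau)$. The two damping factors differ by at most $\kappa\eps|\zeta|+\nu\eps^3|\zeta|^3$. With the bound on $a'$, this gives
\[
|\Psi(\tau-\zeta)-\Psi(\tau)|\lesssim(1+|\zeta|)^3\,h(t)\,h(t_2)^{5/2},
\]
unless the two arguments of $\bar a$ lie on opposite sides of its jump at time $0$. That exception requires $|t_2-\tau|\le|\zeta|$, which confines $s$ to a set of length $2|\zeta|$. It contributes at most $C\eps^{15/2}\int\tau^2\e^{-2\eps\tau}\dd\tau\lesssim\eps^{9/2}$, and it does not occur in (A). By \eqref{mass}, the replacement costs $O(h^{9/2})$.

At the same cost we extend the $\zeta$ integral to $\R$ and replace $M_3^\eps$ by $M_3$. Finally,
\[
\int_\R\ii\zeta\hat M_3(\zeta)\e^{\ii\omega\zeta}\dd\zeta=2\pi M_3'(\omega),\qquad
\tau^2S_1(\tau,0)S_0(s,\tau)S_{-1}(\tau,\tau)=\eps^{-2}Q(\eps\tau,\eps s),
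\]
which proves (ii).
\end{proof}

\section{Reduction to the amplitude equation}\label{sec4}

Set $\rho_b=-\sigma\,1*\pa_xE$. By \eqref{rho}, the field equations in \eqref{VP} hold if and only if
\begin{equation}\label{vol}
\ii k\,\big(E_k+(\sigma+K_k)*E_k\big)=\rho_k^\free+\cR(E)_k\qquad(k\ge1).
\end{equation}
Negative modes are obtained by conjugation.

\subsection{The resolvent at threshold}

Let $D_k^\eps=1+\sigma/z+\cL K_k$, and let $G_k$ be the measure on $[0,\infty)$ with $\cL G_k=1/(\ii kD_k^\eps)$ for large $\Re z$.

\begin{lemma}\label{lem:res}
Assume \eqref{H}. There is $b\in(0,\theta/4)$ such that
\[
G_k=G_k^s+\mathbf 1_{k=1}\,c_\eps\e^{z_\eps t}\dd t,\qquad\int_{[0,\infty)}\e^{bt}\dd|G_k^s|\lesssim1,
\]
where $z_\eps=-\ii\omega+\eps\lambda+O(\eps^2)$, $c_\eps=c_0+O(\eps)$ and $c_0=1/(\ii D_1'(-\ii\omega))$. In (A), $\lambda=0$, $z_\eps=-\ii\omega$ and $c_\eps=c_0$.
\end{lemma}

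\begin{proof}
On $\Re z\ge-\theta/2$, the functions $\cL K_k$ are holomorphic, are $O(k^{-2})$, and tend to zero at infinity. They differ from their values at $\eps=0$ by $O(\eps)$.

Let $\Theta=z/(z+\sigma)$, with $\Theta=1$ if $\sigma=0$. Then $\Theta D_k^\eps=1+\Theta\cL K_k$ is close to $1$ when $k$ or $|z|$ is large. By \eqref{H}, compactness and Rouch\'e's theorem, we can choose $b$, with $2b<\sigma$ if $\sigma>0$, so that these functions are uniformly bounded away from zero on $\Re z\ge-2b$. The one exception is a fixed small disc about $-\ii\omega$ when $k=1$, which contains a single simple zero $z_\eps$. Its expansion follows from
\[
D_1^\eps(z)=D_1(z)+\eps\sum_jq_j\alpha_j\int_0^\infty t\,\e^{-zt}(\hat m_j-\kappa t\hat\mu_j)\dd t+O(\eps^2).
\]

Let $c_\eps$ be the residue of $\cL G_1$ at $z_\eps$. The function
\[
\cL G_k-\frac1{\ii k}-\frac{\mathbf 1_{k=1}\,c_\eps}{z-z_\eps}
\]
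is holomorphic on $\Re z>-2b$ and bounded by $C(|\cL K_k|+(1+|z|)^{-1})$. By Plancherel's theorem it is uniformly square integrable on vertical lines. By the Paley--Wiener theorem it is the Laplace transform of a function bounded in $\e^{-2bt}L^2(0,\infty)$, hence in $\e^{-bt}L^1(0,\infty)$.
\end{proof}

Consequently \eqref{vol} holds as soon as $E_k=G_k*(\rho_k^\free+\cR(E)_k)$. In (A) the convolutions may be interchanged, since $(\sigma+|K_k|)*|G_k|\lesssim1+t$ and $\cR(E)=O(|t|^{-5/2})$.

Since $|\rho_k^\free|\lesssim\eps^{5/2}\e^{-\theta|k|(1+t)}$, we can write
\[
G_k*\rho_k^\free=E_k^\lay+\mathbf 1_{k=1}\,a_0\e^{z_\eps t},\qquad
a_0=c_\eps\int_0^\infty\e^{-z_\eps s}\rho_1^\free(s)\dd s=\eps^{5/2}\big(A_0+O(\eps)\big).
\]
This defines a layer $E^\lay$ satisfying \eqref{Ea}. In (A) both terms are zero.

\subsection{Elimination of the damped modes}

\begin{proposition}\label{prop:red}
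Assume \eqref{H} and fix $L>0$. There are causal maps $W$ and $\cF$ on the ball $|a|_{5/2}\le L$ with the following properties.
\begin{itemize}
\item[(i)] They are bounded and Lipschitz, with values in $Y^{5/2+2\delta}$ and $|\cdot|_{5/2+2\delta}$ respectively.
\item[(ii)] Suppose $a'=\cF(a)$ on an initial segment of $I$, with $a(0)=a_0$ in (F) and (G). Then $E=E^a+W(a)$ and the $f_j$ of Lemma \ref{lem:rho} solve \eqref{VP} on that segment.
\item[(iii)] One has $\cF(a)=\eps\lambda a-\beta N_\eps(a)+R(a)$. On $\tn\cdot$-bounded subsets of the ball, $R$ is bounded and Lipschitz from $\tn\cdot$ to $|\cdot|_{5/2+3\delta}$.
\end{itemize}
\end{proposition}

\begin{proof}
Decompose
\[
\cR(E^a+W)=\cR_2(E^a)+\cR_3(E^a)+\mathcal S(a,W).
\]
The remainder $\mathcal S$ consists of the terms with $n\ge4$, and of those with $n=2,3$ that contain $W$. By \eqref{Rn} and the sentence after it, $\mathcal S$ is bounded and Lipschitz into $Y^{5/2+3\delta}$ when $W$ ranges over a fixed ball of $Y^{5/2+2\delta}$. As a map into $Y^{5/2+2\delta}$, it therefore has size and Lipschitz constant $O(\eps^\delta)$. The first two terms are bounded and Lipschitz into $Y^{5/2+2\delta}$, by Proposition \ref{prop:echo}(i) and \eqref{Rn}.

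It follows that $W\mapsto G^s*\cR(E^a+W)$ is a contraction on a large ball of $Y^{5/2+2\delta}$. Its fixed point $W(a)$ is Lipschitz in $a$. It is causal because the iterates starting from zero are. Define
\[
\cF(a)=(z_\eps+\ii\omega)a+c_\eps\e^{\ii\omega t}\cR(E^a+W(a))_1 .
\]
This gives (i). Integrating $a'=\cF(a)$ yields $\e^{-\ii\omega t}a=a_0\e^{z_\eps t}+c_\eps\e^{z_\eps\cdot}*\cR(E)_1$; in (A) we use that $a\to0$ at $-\infty$. Hence $E=G*(\rho^\free+\cR(E))$, which gives (ii).

For (iii), both $\cR_2(E^a)$ and $\mathcal S$ are controlled in $Y^{5/2+3\delta}$, since $\frac52+3\delta\le4$. It remains to apply Proposition \ref{prop:echo}(ii), the expansions of $z_\eps$ and $c_\eps$, and the identity $2\pi c_0M_3'(\omega)=-\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We work in (F) with $L=1+\sup_{[0,T_0]}|A|$, and write $a(t)=\eps^{5/2}A^\eps(\eps t)$. Since $\cF$ is causal, it acts on amplitudes defined on an initial segment, which we may extend by a constant. By Proposition \ref{prop:red}(i) and Picard iteration, $a'=\cF(a)$, $a(0)=a_0$ has a solution until $|A^\eps|$ reaches $L$. Up to that time $|(A^\eps)'|\lesssim1$, so part (iii) gives
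\begin{equation}\label{pert}
(A^\eps)'=\lambda A^\eps-\beta N(A^\eps)+O(\eps^{1/2}),\qquad A^\eps(0)=A_0+O(\eps).
\end{equation}
We also have $|N(A^\eps)-N(A)|(T)\lesssim\sup_{[0,T]}|A^\eps-A|$. Gronwall's lemma gives $\|A^\eps-A\|_{C^1}\lesssim\eps^{1/2}$, so the level $L$ is not reached on $[0,T_0]$. The stated estimate follows from part (ii), \eqref{Ea} and $W=O(\eps^{7/2})$.

For uniqueness, two solutions satisfy $\|E-\tilde E\|_{L^\infty}(t)\lesssim\sup_{[0,t]}\sum_j\|f_j-\tilde f_j\|_{L^1}$ and
\[
\frac{\mathrm d}{\mathrm dt}\|f_j-\tilde f_j\|_{L^1}\le|\alpha_j|\,\|E-\tilde E\|_{L^\infty}\|\pa_v(\mu_j^\eps+f_j)\|_{L^1}.
\]
They coincide by Gronwall's lemma.
\end{proof}

\section{Nonlinear saturation and explosion}\label{sec5}

\subsection{Saturation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Set $\beta_1=\beta/\Re\beta$, $\Omega=\Im\lambda-\gamma\Im\beta_1$, and $A(T)=A_\infty\e^{\ii\Omega T}B(\gamma T)$. In this proof $t$ denotes the argument of $B$. Since $N$ commutes with multiplication by $\e^{\ii\Omega T}$, equation \eqref{BB} becomes
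\begin{equation}\label{B}
B'=\beta_1\big(B-\langle B(t_1)B(t_2)\bar B(t_3)\rangle\big),\qquad0<|B(0)|\le1 .
\end{equation}
Here $t_1=t-\gamma\tau$, $t_2=t_1-\gamma s$, $t_3=t_2-\gamma\tau$, and $\langle\cdot\rangle$ is the average with density $Q/Q_0$. Note that $\Re\beta_1=1$ and $\langle\tau^2\rangle<\infty$. Let
\[
o_\gamma=\big\langle\min\big(1,\gamma(2\tau+s)\big)\big\rangle,\qquad P(t)=\langle\mathbf 1_{t_3\ge0}\rangle .
\]
Then $\gamma\lesssim o_\gamma\to0$ as $\gamma\to0$, and $1-P(t)\le o_\gamma/\min(1,t)$. Implicit constants in this proof depend only on $\beta,\nu,\kappa$. We write $C_*$ for constants that may depend on all the fixed data.

\emph{Step 1: approach to the unit circle.} While $|B|\le2$ we have $|B'|\le10|\beta_1|$. Comparing the delayed values with $B(t)$ gives
\begin{equation}\label{SL}
B'=\beta_1(1-P|B|^2)B+O(o_\gamma),\qquad|B|'=|B|-P|B|^3+O(o_\gamma).
\end{equation}
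The level $2$ cannot be reached before time $1/(10|\beta_1|)$. After that time $P=1+O(o_\gamma)$, so $|B|'<0$ at this level for small $\gamma$. Thus $B$ is global and $|B|<2$.

Let $\ell=(2|\beta_1|)^{-1/2}$. As long as $|B|$ has been increasing and is at most $\ell$, \eqref{B} gives $|B|'\ge|B|-|\beta_1||B|^3\ge|B|/2$. So if $|B(0)|<\ell$, then $|B|$ increases until it reaches $\ell$. By \eqref{SL} it cannot cross $\ell$ downwards. Hence $\inf|B|>0$.

Put $u=\log|B|$ and $w=B'/B$, so that $u'=\Re w$. By \eqref{SL} there is $t_0\geq1$ such that
\begin{equation}\label{near}
|u|+|w|\lesssim o_\gamma\qquad(t\ge t_0).
\end{equation}

\emph{Step 2: comparison modulo the phase.} In these variables \eqref{B} reads
\[
w=\beta_1\big(1-\langle\mathbf 1_{t_3\ge0}\,\e^\Phi\rangle\big),\qquad
\Phi=2u(t_2)-\int_{t_1}^tw-\int_{t_3}^{t_2}\bar w .
\]
Both integrals are over intervals of length $\gamma\tau$. The long delay $s$, which has infinite mean when $\kappa=0$, therefore causes no accumulation of phase.

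Apply Proposition \ref{prop:red} in (G) with $L=3A_\infty$. It gives $A^\eps$ satisfying \eqref{pert}, uniformly in time, as long as $|A^\eps|<L$. Define $B^\eps,u^\eps,w^\eps,\Phi^\eps$ from $A^\eps$ in the same way, and set
\[
\Delta(t)=\sup_{[0,t]}\big(|u^\eps-u|+|w^\eps-w|\big).
\]
Gronwall's lemma and $\inf|B|>0$ give $\Delta(t_0)\le C_*\eps^{1/2}$.

Suppose $t\ge t_0$ and $\Delta=\Delta(t)\le1/10$. Then $|B^\eps|\le2\e^{1/10}<3$ on $[0,t]$, and $|B(t)|,|B^\eps(t)|\ge1/4$. Hence $\Re\Phi$ and $\Re\Phi^\eps$ are bounded above, so that
\[
\e^{\Phi^\eps}-\e^\Phi=\e^\Phi(\Phi^\eps-\Phi)+O(|\Phi^\eps-\Phi|^2).
\]
Moreover, $\langle\mathbf 1_{t_3\ge0}\e^\Phi\rangle=1+O(o_\gamma)$ by \eqref{near}, and
\[
|\Phi^\eps-\Phi-2(u^\eps-u)(t)|\le\big(4\min(1,t-t_3)+2\gamma\tau\big)\Delta .
\]
Averaging, we obtain
\begin{equation}\label{diff}
w^\eps-w=-2\beta_1(u^\eps-u)+O\big((o_\gamma+\Delta)\Delta+C_*\eps^{1/2}\big).
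\end{equation}
The real part of \eqref{diff} is a differential equation for $u^\eps-u$ with damping rate $2$. We integrate it from $t_0$ and insert the result in \eqref{diff}, to find
\[
\Delta(t)\lesssim C_*\eps^{1/2}+(o_\gamma+\Delta(t))\Delta(t).
\]
Choose first $\gamma_0$ and then $\eps_0$ small. By continuity, $A^\eps$ is global and $\Delta\le C_*\eps^{1/2}$ for all time. Thus $\big||A^\eps|-|A|\big|\le C_*\eps^{1/2}$. The estimate of the theorem follows with $\vartheta_\eps$ the argument of $a\,\e^{-\ii\omega\cdot}$.

\emph{Step 3: the limit.} Let $\Delta_\infty=\limsup_{t\to\infty}(|u|+|w|)$. For each fixed $t'$, the set $\{t_3<t'\}$ has vanishing mass as $t\to\infty$, and $\e^\Phi$ is bounded. On its complement we repeat the computation of \eqref{diff}, now comparing $(u,w)$ with $(0,0)$. Letting $t'\to\infty$ gives
\[
\limsup_{t\to\infty}|w+2\beta_1u|\lesssim(o_\gamma+\Delta_\infty)\Delta_\infty .
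\]
With \eqref{near}, this implies $\Delta_\infty\lesssim o_\gamma\Delta_\infty$. Hence $\Delta_\infty=0$ and $|A|\to A_\infty$.
\end{proof}

\subsection{Self-similar amplitudes}

We now work in (A), where $N_\eps=N$ has kernel $\tau^2$. Power laws with a complex exponent are a classical ansatz for equations of this type \cite{GC89,Br97}. We need one for every phase of $\beta$.

\begin{lemma}\label{lem:ss}
For every $\beta\ne0$ there are $c>0$ and $\varsigma\in\R$ such that $a_*(t)=c|t|^{-5/2-\ii\varsigma}$ solves $a_*'=-\beta N(a_*)$ on $(-\infty,0)$.
\end{lemma}

\begin{proof}
For $\Re z\ge0$, define
\[
J(z)=\int_0^\infty\!\!\int_0^\infty\frac{\tau^2\dd s\dd\tau}{\big[(1+\tau)(1+\tau+s)\big]^{5/2+z}(1+2\tau+s)^{5/2-z}},\qquad Z(z)=\frac{J(z)}{5/2+z}.
\]
By scaling, the equation for $a_*$ is $Z(\ii\varsigma)=-1/(\beta c^2)$.

Substitute $x=\tau/(1+\tau)$ and $y=(\tau+s)/(1+\tau+s)$, and then $\xi=xy$. This gives
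\[
J(z)=\int_0^1H(\xi)(1-\xi)^z\dd\xi,\qquad H(\xi)=(1-\xi)^{-5/2}\int_\xi^{\sqrt\xi}x(1-x)(1-\xi/x)^3\dd x .
\]
We have $0\le H(\xi)\le\xi/2$, and $H(\xi)\sim\xi/2$ as $\xi\to0$. So $Z$ is continuous on the closed half-plane, holomorphic in its interior, and tends to zero at infinity. By dominated convergence, $n^3Z(nz)\to1/(2z^3)$ as $n\to\infty$, locally uniformly in $\Re z>0$. This limit takes the value $-1/\beta$ in the open half-plane. By Hurwitz's theorem, the set
\[
U=\{\varrho>0:\ Z(z)=-\varrho/\beta\text{ for some $z$ with }\Re z>0\}
\]
contains $n^{-3}$ for large $n$.

The set $U$ is bounded, and it is open by the open mapping theorem. Let $\varrho_*=\sup U$, so that $\varrho_*\notin U$. Since $Z$ vanishes at infinity, it attains the value $-\varrho_*/\beta$ on the closed half-plane. This must happen at a point $\ii\varsigma$, and we take $c=\varrho_*^{-1/2}$.
\end{proof}

\subsection{Explosive solutions of the kinetic system}

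\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Proposition \ref{prop:red} in (A) with $L=2c$. We seek $a(t)=a_*(t)(1+y(\xi))$, where $\xi=-\log|t|\le\log\eps$, so that $h=\e^\xi$.

Rescale $\tau$ and $s$ by $|t|$ in $N(a)$. The delays in $\xi$ become $\log(1+\tau)$, $\log(1+\tau+s)$ and $\log(1+2\tau+s)$. They are weighted by the integrand of $J(\ii\varsigma)$, which is integrable. After division by $ha_*$, the constant terms cancel by Lemma \ref{lem:ss}, and $a'=\cF(a)$ takes the form
\begin{equation}\label{y}
\pa_\xi y+\mathsf M*y=\mathcal N(y)+\frac{R(a)}{ha_*}.
\end{equation}
Here $y$ is viewed as a vector in $\R^2$, and $\mathsf M$ is a finite matrix-valued measure on $[0,\infty)$. The term $\mathcal N$ is a sum of causal quadratic and cubic forms, bounded in the supremum norm. Neither $\mathsf M$ nor $\mathcal N$ depends on $\eps$.

The function $\det(z+\cL\mathsf M(z))$ is holomorphic in $\Re z>0$ and nonzero for large $|z|$. It has finitely many zeros in $\Re z\ge\frac1{10}$. Choose $\chi\in(\frac1{10},\frac15)$ such that none lies on $\Re z=\chi$. On this line, $z^{-1}$ and $z^{-1}\cL\mathsf M(z)$ are Fourier transforms of $L^1$ functions. By Wiener's lemma, so is
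\[
(z+\cL\mathsf M)^{-1}=z^{-1}(1+z^{-1}\cL\mathsf M)^{-1}.
\]
Hence $\pa_\xi+\mathsf M*$ has a bounded inverse from $\e^{\chi\xi}C_b(\R)$ to $\e^{\chi\xi}C_b^1(\R)$.

Given a source on $\xi\le\log\eps$, extend it continuously by a multiple of $\e^{\chi\xi}$, apply this inverse, and restrict. Since $\pa_\xi+\mathsf M*$ is causal, this defines a right inverse on the half-line, with norm independent of $\eps$.

Consider the unit ball for $\|y\|=\sup\e^{-\chi\xi}(|y|+|\pa_\xi y|)$. On it, $y\mapsto a$ is bounded and Lipschitz for $\tn\cdot$, and $|a|_{5/2}\le L$. In $\e^{\chi\xi}C_b$, the term $\mathcal N(y)$ has size and Lipschitz constant $O(\eps^\chi)$. By Proposition \ref{prop:red}(iii) and $\frac52+3\delta-\frac72=\frac15$, the last term of \eqref{y} has size and Lipschitz constant $O(\eps^{1/5-\chi})$. For one fixed small $\eps$, the contraction principle gives a solution of \eqref{y}.

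Set $t_*=-1/\eps$. By Proposition \ref{prop:red}(ii), $E=E^a+W(a)$ is the field of a solution of \eqref{VP}. Its expansion follows from $a-a_*=O(|t|^{-5/2-\chi})$ and $W=O(|t|^{-33/10})$. The bound on $f_j$ is in Lemma \ref{lem:rho}, and the bound on $\rho_b$ follows by integrating $\sigma\pa_xE$ from $-\infty$.
\end{proof}

\appendix
\section{Two equilibria at threshold}\label{app}

The Lorentzian $\ell_u(v)=\pi^{-1}(1+(v-u)^2)^{-1}$ is analytic for $\theta<1$. For $k\ge1$,
\[
\int_0^\infty t\,\e^{-zt}\hat\ell_u(kt)\dd t=(z+k+\ii ku)^{-2}.
\]

\emph{A beam in a conducting background.} Take one species with $q_1=\alpha_1=1$, $\mu_1=9\ell_u$ and $\sigma=4$. The zeros of $D_k$ are those of the monic cubic
\[
(z+4)(z+k+\ii ku)^2+9z .
\]
For $u=0$ they lie in $\Re z<0$, by the Routh--Hurwitz criterion. A zero $z=-\ii kc$ with $c$ real requires, with $y=u-c$,
\[
k^2+\frac{4\ii k}c=\frac{9(y^2-1+2\ii y)}{(1+y^2)^2}.
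\]
The real part of the right-hand side is at most $9/8$. Hence $k=1$ and $y^2\in\{2,5\}$, and the imaginary part gives $|u|\in\{2\sqrt2,\,13/\sqrt5\}$. By continuity of the roots in $u$, \eqref{H} holds at $u=2\sqrt2$, with
\[
\omega=\sqrt2,\qquad D_1'(-\ii\omega)=\frac{16+2\sqrt2\,\ii}3,\qquad\beta=\frac{2+8\sqrt2\,\ii}{11}.
\]
For $\kappa=0$ and $m_1=-s\mu_1'$ one finds $\Re\lambda=\sqrt2\,s/22$. This equilibrium thus illustrates all three theorems, with $s>0$ small in Theorem \ref{thm2}.

\emph{Two species without background damping.} Take $\sigma=0$, $|\alpha_1|\ne|\alpha_2|$, and
\[
q_1\alpha_1\mu_1=\tfrac92\ell_{\sqrt2},\qquad q_2\alpha_2\mu_2=\tfrac92\ell_{-\sqrt2}.
\]
With $y=(z+k)^2$, the equation $D_k=0$ becomes $(y+2k^2)^2+9(y-2k^2)=0$. This quadratic has two distinct real roots, is increasing for $y\ge0$, and equals $9k^2(k^2-1)$ at $y=k^2$. Hence \eqref{H} holds with $\omega=0$. Since $M_3'(0)=\sqrt2(\alpha_1^2-\alpha_2^2)/\pi\ne0$, Theorem \ref{thm3} applies to this Vlasov--Poisson equilibrium.

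\end{document}
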